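# The facial and cyclic coloring conjectures hold for all large parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all sufficiently large $\ell$, every plane graph has an $\ell$-facial coloring with $3\ell+1$ colors, as conjectured by Král', Madaras and Škrekovski. The best previous bound was $\lfloor 7\ell/2\rfloor+6$. The same theorem proves, for all sufficiently large parameters, the Cyclic Coloring Conjecture, the Facial Edge-Coloring Conjecture, and the $3\ell$-Conjecture for triangle-free plane graphs. All four bounds are sharp.

## 1. Introduction

Plane graphs are finite and may have loops and parallel edges. A vertex coloring is *cyclic* if distinct vertices on a common face receive distinct colors. It is *$\ell$-facial* if distinct vertices receive distinct colors whenever they are joined by a segment of length at most $\ell$ of the boundary walk of a face. An *$\ell$-facial edge-coloring* is defined in the same way, for distinct edges at most $\ell$ steps apart on a boundary walk. See [4] for a survey. We consider four conjectures.

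**The Cyclic Coloring Conjecture** (Borodin [3], following Ore and Plummer [19]) asserts that $\lfloor 3\Delta^*/2\rfloor$ colors suffice for a cyclic coloring if every face has at most $\Delta^*$ vertices. It is known for $\Delta^*=3$ (the Four Color Theorem), for $\Delta^*=4$ [3], and for $\Delta^*=6$ [12]. Sanders and Zhao [21] proved the bound $\lceil 5\Delta^*/3\rceil$. Amini, Esperet and van den Heuvel [1] proved the bound $(3/2+o(1))\Delta^*$.

**The Facial Coloring Conjecture** (Král', Madaras and Škrekovski [15]) asserts that $3\ell+1$ colors suffice for an $\ell$-facial coloring. It implies the Cyclic Coloring Conjecture for odd $\Delta^*$, and it was open for every $\ell\ge2$. The bound $\lfloor18\ell/5\rfloor+2$ of [15] was improved to $\lfloor7\ell/2\rfloor+6$ by Havet, Král', Sereni and Škrekovski [10]. To our knowledge this was the best general bound, so even the leading coefficient was undetermined.

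**The $3\ell$-Conjecture** (Dvořák, Škrekovski and Tancer [8]; see [11]) asserts that $3\ell$ colors suffice if the graph is triangle-free.

**The Facial Edge-Coloring Conjecture** (Lužar et al. [17]) asserts that $3\ell+1$ colors suffice for an $\ell$-facial edge-coloring. It is known for $\ell\le2$ [17], and Horňák, Lužar and Štorgel [13] proved it for $\ell=3$. Problem 1 of [13] asks for a proof for all large $\ell$.

**Theorem 1.** *The following hold for all sufficiently large integers $\ell$ and $\Delta^*$.*

1. *Every plane graph has an $\ell$-facial coloring with $3\ell+1$ colors.*
2. *Every triangle-free plane graph has an $\ell$-facial coloring with $3\ell$ colors.*
3. *Every plane graph has an $\ell$-facial edge-coloring with $3\ell+1$ colors.*
4. *Every plane graph with at most $\Delta^*$ vertices on each face has a cyclic coloring with $\lfloor3\Delta^*/2\rfloor$ colors.*

The known examples show that all four bounds are sharp. For part 1, replace the three edges at one vertex of $K_4$ by paths of length $\ell$. For parts 2 and 3, join two vertices by paths of lengths $\ell,\ell,\ell+1$. For part 4, take a triangular prism whose triangles are joined by paths with $\lfloor\Delta^*/2\rfloor$, $\lfloor\Delta^*/2\rfloor$ and $\lceil\Delta^*/2\rceil$ vertices.

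Our threshold is effective but enormous, and we do not settle the remaining small cases.

We prove one statement that covers all four parts. Given an integer $D$, put $\ell=\lfloor(D-1)/2\rfloor$. Two distinct vertices *conflict* if they lie on a common closed boundary walk of length at most $D$, or are joined by a segment of length at most $\ell$ of a boundary walk. A coloring is *valid* if conflicting vertices receive distinct colors.

**Theorem 2.** *For all sufficiently large $D$, every plane graph has a valid coloring with $\lfloor3D/2\rfloor$ colors, and every triangle-free plane graph has one with $\lfloor3D/2\rfloor-1$ colors.*

*Deduction of Theorem 1.* Parts 1 and 2 follow by taking $D=2\ell+1$. For part 3, apply part 1 to the medial graph. Every boundary walk, read as a sequence of edges, is a boundary walk of the medial graph.

For part 4, consider each face with at least two vertices. Draw inside it a star joining a new point to each of its vertices, and replace the star by a cycle through those vertices that closely surrounds it. This cycle bounds a face of length at most $\Delta^*$. Apply Theorem 2 with $D=\Delta^*$. ∎

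**Method.** The asymptotic result of [1] reduces cyclic coloring to list edge-coloring and applies a theorem of Kahn [14]. Lu and Wang [16] recently refined that approach, treating dense triangles separately, to prove Wegner's conjecture for large maximum degree. Our Section 3 plays a similar role to their treatment of triangles. However, colors may repeat on a long face, so facial coloring is not an edge-coloring problem.

We start instead from the fractional version of Reed's bound, $\chi_f\le(\Delta+\omega+1)/2$, due to Molloy and Reed [18]. A vertex of degree two has fewer than $2D$ conflicts. We show that, in a minimal counterexample, cliques of such vertices have size at most about $D$ (Sections 2 and 3). Vertices of higher degree can be treated as lying on a single face (Section 4). Reed's bound then gives about $3D/2$ colors fractionally. We improve this by a constant factor (Section 5), and use planarity to round the fractional coloring at a smaller cost (Sections 6 and 7).

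Throughout, $D$ is sufficiently large, and $O(1)$ denotes a quantity bounded independently of $D$ and of the graph.

## 2. A minimal counterexample

Suppose that one of the two assertions of Theorem 2 fails. Let $k$ be the corresponding number of colors, and let $G$ be a counterexample to that assertion with $|V(G)|+|E(G)|$ minimum. Then $G$ is connected. We have

$$k\ge D+\ell-1,\qquad 2D-1-k=\begin{cases}\ell&\text{in the general case,}\\ \ell+1&\text{in the triangle-free case.}\end{cases}\tag{1}$$

A *2-vertex* is a vertex of degree two. The following reductions are of a standard kind; compare [13, 15].

**Lemma 3.**

(a) *Every cycle of length at most $D$ bounds a face.*

(b) *$G$ is simple and 2-connected.*

(c) *Every 2-vertex conflicts with at least $k$ vertices.*

*Proof.* (a) Otherwise both sides of such a cycle $Z$ contain edges. By minimality, color $Z$ together with its interior, and separately $Z$ together with its exterior. In both graphs $Z$ bounds a face, so its vertices receive distinct colors. Permute the colors so that the two colorings agree on $Z$. Their union is valid, a contradiction.

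(b) A loop or a 2-cycle bounds a face by (a), and deleting one of its edges preserves all conflicts. So $G$ is simple.

Suppose $v$ is a cut vertex. By planarity, $G=G_1\cup G_2$, where $G_1,G_2$ are smaller connected graphs meeting only in $v$, and the edges of $G_1$ are consecutive around $v$. The boundary walks of $G$ are those of $G_1$ and $G_2$, except that two of them, $W_1$ in $G_1$ and $W_2$ in $G_2$, are concatenated. We regard both as starting and ending at $v$. Any conflict in $G$ between two vertices of $G_i$ is also a conflict in $G_i$.

Color both graphs validly with $0,\dots,k-1$, giving $v$ color $0$. For a color $\alpha\ne0$, let $d_i(\alpha)$ be the least $j$ such that $\alpha$ occurs $j$ steps from the start or from the end of $W_i$. Put $d_i(\alpha)=\infty$ if there is no such $j$. At most $2j$ nonzero colors have $d_i(\alpha)\le j$. We may therefore rename the nonzero colors in each graph so that
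$$d_1(\alpha)\ge\alpha/2,\qquad d_2(\alpha)\ge(k-\alpha)/2 .$$
Suppose that $x\in G_1-v$ and $y\in G_2-v$ conflict and both have color $\alpha$. Then $x$ also conflicts with $v$, so $\alpha\neq0$. Moreover $d_1(\alpha)+d_2(\alpha)\le D/2<k/2$, which is impossible. Thus the combined coloring is valid, a contradiction.

(c) Let $v$ be a 2-vertex with neighbors $x,y$. Replacing the path $xvy$ by an edge preserves all conflicts among the other vertices. If this creates a triangle in the triangle-free case, then $v$ lies on a 4-cycle $vxwy$, which bounds a face by (a). In that case delete $v$ instead. The other boundary walk through $v$ now uses $xwy$ in place of $xvy$, so again the conflicts are preserved. A valid coloring of the smaller graph extends to $v$ unless $v$ has at least $k$ conflicts. ∎

Every face $f$ is now bounded by a cycle, whose length we denote by $|f|$. Distance *on $f$* is measured along this cycle, and a conflict caused by this cycle is a conflict *through $f$*. A vertex has at most $D-1$ conflicts through each incident face, all at distance at most $\ell+1$ on that face. By Lemma 3(c), $G$ is not a cycle.

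A *branch vertex* has degree at least three. A *thread* is a path whose two ends are branch vertices and whose internal vertices, if any, are 2-vertices. Every 2-vertex belongs to exactly one thread, and every thread lies on exactly two faces.

If two edges at a vertex both lie on the same two faces, then that vertex has degree two. Hence a nontrivial path lying on two faces is contained in a thread. Also, distinct threads lying on the same two faces are disjoint.

**Lemma 4.**

(a) *Every thread has at most $\ell$ vertices in the general case, and at most $\ell+1$ in the triangle-free case.*

(b) *Every face has at least three branch vertices.*

(c) *Let $P,Q$ be paths with the same two ends, lying on distinct faces $f,g$ respectively. If their total length is at most $D$, then one of them lies on both faces, and so is contained in a thread.*

*Proof.* (a) Put $j=2D-1-k\le\ell+1$, and suppose a thread has a subpath with $j+1$ vertices. An internal vertex of this subpath conflicts with the other $j$ through both of its faces. It therefore has at most $2(D-1)-j=k-1$ conflicts, contradicting Lemma 3(c).

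(b) Otherwise some face consists of two threads $T_1,T_2$. As $G$ is simple, we may assume that $T_1$ has an internal vertex $v$. It has at most $D-1$ conflicts through its other face, and these include the rest of $T_1$. Any further conflict is with one of the at most $\ell-1$ internal vertices of $T_2$. By (1), this contradicts Lemma 3(c).

(c) Assume $P\ne Q$. There are subpaths $P'\subseteq P$ and $Q'\subseteq Q$ with the same ends whose union is a cycle. This cycle bounds a face $\phi$. If $\phi\notin\{f,g\}$, then all internal vertices of $P'$ and $Q'$ are 2-vertices, contradicting (b). Suppose by symmetry that $\phi=f$. The ends of $P$ lie on $f$ and are not internal to $P'$, so they lie on $Q'$. Hence $Q'=Q$, and $Q$ lies on $f$. ∎

## 3. Cliques are small

For the rounding we need a slightly enlarged conflict relation. Put
$$r=\lfloor10^{-10}D\rfloor,\qquad \rho=2r+1,\qquad L=\ell+\rho .$$
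Then $2L+1-2\rho\le D\le 2L$. Two vertices are *close on $f$* if both lie on $f$ and their distance on $f$ is at most $L$.

**Lemma 5.** *If $K$ is a set of 2-vertices, every two of which are close on some face, then $|K|\le2L+10\rho$.*

*Proof.* We begin with an observation. Let $A,B$ be disjoint nonempty sets such that every vertex of $A$ is close on $f$ to every vertex of $B$. Then
$$|A|+|B|\le2L+2.\tag{2}$$
Indeed, we may assume that $m=|f|-2L-1>0$. For each $x\in A$, the vertices not close to $x$ on $f$ form an interval of $m$ vertices avoiding $B$. These $|A|$ intervals are distinct. Cutting the cycle at a vertex of $B$ shows that their union has at least $|A|+m-1$ vertices. This proves (2).

Suppose that $|K|>2L+10\rho$. Each vertex of $K$ lies on a pair of faces, and any two of these pairs intersect. So either all the pairs contain one face $f$, or they are the three pairs from a set of three faces.

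Consider the first case. If not all the pairs are equal, let $A$ consist of the vertices with one particular pair. Then (2) applies to $A$ and $K\setminus A$, a contradiction. If all the pairs equal $\{f,g\}$, then by planarity $K$ has the same cyclic order on $f$ and $g$, up to reversal. Any two of its vertices are at most $L$ steps apart in this order. So $|K|\le2L+1$, again a contradiction.

Thus there are faces $f,g,h$ and a partition of $K$ into three nonempty *classes*:
$$A\text{ lies on }g,h;\qquad B\text{ lies on }f,h;\qquad C\text{ lies on }f,g.$$
By (2), each class has at least two vertices. All definitions and claims below also apply with the three faces permuted.

Choose a point in each of $f,g,h$. Through each vertex of $K$ draw an arc joining the points in its two faces, without crossings and meeting $G$ only in that vertex. The resulting plane multigraph on three points has two triangular regions, which we call *top* and *bottom*. Its other regions are digons. Each class is thereby ordered from top to bottom.

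The *span* of $A$ on $h$ is the path on $h$ between the top and bottom vertices of $A$ that avoids $B$. It contains $A$, and we denote its length by $a_h$. The other path on $h$ with these ends is the *outer path* of $A$ on $h$. Define $a_g,b_f,b_h,c_f,c_g$ similarly.

The cycle $h$ consists of the spans of $A$ and $B$, a *top link* joining their top ends, and a *bottom link* joining their bottom ends. Each link lies in the closure of the corresponding triangular region. Hence the three top links are disjoint from the three bottom links.

Call $B$ *wide on $h$* if
$$|h|-b_h\le2L+2-|B|.\tag{3}$$

**Claim 1.** *If $B$ is not wide on $h$, then $|h|>D$ and $|B|\le L$. Moreover, either $|A|+|B|\le L+1$ or*
$$|h|-a_h\le2L+3-|A|-|B|.\tag{4}$$

Put $m=|h|-2L-1$. The failure of (3) says that the span of $B$ on $h$ has fewer than $m$ vertices outside $B$. In particular $m>0$, so $|h|>D$.

For $x\in A$, the interval of $m$ vertices not close to $x$ on $h$ avoids $B$. It is too long to fit inside the span of $B$, so it avoids that span. The span therefore lies in one of the two paths of length $L$ on $h$ starting at $x$. In particular $|B|\le L$.

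Partition $A$ into $A_1,A_2$ according to whether this path reaches $B$ through the top link or the bottom link. Let $t_1,t_2\geq 1$ be the lengths of these links. If $A_i\ne\emptyset$, its vertex farthest from the corresponding link gives
$$|A_i|-1+t_i+b_h\le L.$$
Recall that $b_h\ge|B|-1$. If one of $A_1,A_2$ is empty, we obtain $|A|+|B|\le L+1$. Otherwise, add the two inequalities and use $|h|-a_h=t_1+t_2+b_h$ to obtain (4).

**Claim 2.** *Each class has at most $L+\rho+1$ vertices.*

By Claim 1, we may assume that $B$ is wide on both $f$ and $h$. Neither of its two outer paths lies on both faces, since one contains $A$ and the other contains $C$. Lemma 4(c) gives $D+1\le4L+4-2|B|$, which proves the claim.

It follows that any two classes together have more than $L+1$ vertices. So (4) holds whenever $B$ is not wide on $h$.

**Claim 3.** *Every class is wide on both of its faces.*

Suppose $B$ is not wide on $h$. Consider the outer path of $A$ on $h$ and the span of $A$ on $g$. They lie on opposite sides of the closed curve formed by the top and bottom arcs of $A$, so together they form a cycle.

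This cycle passes through 2-vertices of both $A$ and $B$. It therefore has $h$ on one side and both $f$ and $g$ on the other. The only face it could bound is $h$, and $|h|>D$. By Lemma 3(a), its length exceeds $D$. Using (4), we get
$$a_g>D-(|h|-a_h)\ge|A|+|B|-2\rho-2.$$
If $C$ is wide on $g$, then $a_g\le|g|-c_g\le2L+2-|C|$. This gives $|K|<2L+2\rho+4$, a contradiction.

So $C$ is not wide on $g$. Since $|h|-a_h\ge|B|+1$, inequality (4) gives $|A|+2|B|\le2L+2$. The same argument on $g$ gives $|A|+2|C|\le2L+2$. Adding these yields $|K|\le2L+2$, again a contradiction.

**Claim 4.** *Each class lies in a single thread.*

By Claim 3, $a_h\le2L+2-|B|$ and $a_g\le2L+2-|C|$. Between two consecutive vertices of $A$, the subpaths of its two spans therefore have total length at most
$$a_h+a_g-2(|A|-2)\le4L+8-|K|-|A|\le D.$$
Lemma 4(c) proves the claim.

Denote these threads by $T_A,T_B,T_C$. The two spans of each class coincide and lie in the interior of its thread.

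We can now determine $G$. Let $e_h$ be the total length of the two links on $h$. By (3),
$$e_h\le2L+3-|A|-|B|<|C|,\qquad e_f+e_g+e_h\le6L+9-2|K|\le D.\tag{5}$$
Let $G_0$ be the union of the cycles $f,g,h$. It is 2-connected. Every face of $G_0$ other than $f,g,h$ is bounded by a cycle of link edges. That cycle has length at most $D$ and has $f,g,h$ on its other side. By Lemma 3(a), the face is also a face of $G$. Thus $G=G_0$.

Let $w$ be a common vertex of $g$ and $h$ outside the span of $A$. It lies on both their top links or on both their bottom links. Apply Lemma 4(c) to the subpaths of these links from $A$ to $w$. It follows that $w\in T_A$.

Put $U=V(T_A)\cup V(T_B)\cup V(T_C)$ and $R=V(G)\setminus U$. We have shown that each vertex of $R$ lies on exactly one of $f,g,h$. Partition $R$ accordingly into $R_f,R_g,R_h$. By (5),
$$|R_f|<|A|,\qquad |R_g|<|B|,\qquad |R_h|<|C|.$$
Give the vertices of $U$ distinct colors. Color $R_f,R_g,R_h$ injectively with colors used on $A,B,C$, respectively. Vertices of equal color then have no common face, so this coloring is valid. Hence $|U|>k$. In the general case this contradicts $|U|\le3\ell$.

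In the triangle-free case we have $|U|\ge3\ell+1$, so each of the three threads has at least $\ell-1$ vertices. The outer path of $B$ on $h$ contains $T_A$ and $R_h$ in its interior. By (3), $|B|+|R_h|\le2L+2-\ell$. Adding this to the corresponding inequalities for $C$ on $f$ and $A$ on $g$ gives
$$|R|\le 6L+6-3\ell-|K|<\ell+6-6\rho\le\ell-6 .$$
Every face other than $f,g,h$ has all its vertices in $R$ or among the at most six ends of the three threads. Since $G=G_0$, a vertex of $R$ would be a 2-vertex with at most $D-1+|R|+5<k$ conflicts. So $R=\emptyset$.

Each of the three threads has one end on the top links and one on the bottom links. A fourth face would be bounded only by top links or only by bottom links, so it would have at most three vertices. This is impossible, because $G$ is simple and triangle-free. Thus $G$ has three faces. By Euler's formula it has at most two branch vertices, contradicting Lemma 4(b). ∎

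## 4. Assigning vertices to faces

We will use the following count twice.

**Lemma 6.** *In a simple planar bipartite graph with parts $X,Y$, the vertices of $Y$ of degree at least three have total degree at most $6|X|$. The vertices of $Y$ of degree two have at most $3|X|$ distinct neighborhoods.*

*Proof.* If $e$ is the total degree in the first statement, Euler's formula gives $e\le2(|X|+e/3)$. The neighborhoods in the second statement are the edges of a simple planar graph on $X$. ∎

A *unit* is a single branch vertex or the set of internal vertices of a thread.

Partition the vertices of each face into paths along that face, called *sectors*. Each sector has $\ell+1$ vertices, except possibly one per face that has fewer. Sectors of different faces are regarded as distinct. Since $4L+1\le5(\ell+1)$, the vertices within distance $2L$ of a given vertex on $f$ meet at most seven sectors of $f$.

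**Lemma 7.** *Each vertex can be assigned an incident face, its owner, so that the following holds. For every face $f$ and vertex $v$ on $f$, the vertices within distance $2L$ of $v$ on $f$ that are not owned by $f$ are covered by at most $200$ units.*

*Proof.* A *cell* is a maximal set of vertices that belong to the same unit and to exactly the same sectors.

Two distinct sectors contain at most three common cells. Indeed, if they meet, they belong to different faces $f,g$. By Lemma 4(c), any two of their common vertices lie in a thread common to $f$ and $g$. Such threads are disjoint. So, if there are at least two common vertices, they all lie in one thread. Its ends contribute at most two cells, and its interior contributes at most one.

The incidence graph of sectors and vertices is planar: draw the node for each sector inside its face, beside the sector. Keeping one vertex from each cell shows that the incidence graph of sectors and cells is planar.

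Let $X$ be a nonempty set of sectors. By Lemma 6, the cells lying in at least two sectors of $X$ have at most
$$6|X|+2\cdot3\cdot3|X|=24|X|$$
incidences with $X$. So some sector in $X$ contains at most $24$ cells that also lie in another sector of $X$.

Starting with all sectors, repeatedly remove such a sector. Let the owner of a vertex be the face of the last removed sector containing it. In each sector of $f$, the vertices not owned by $f$ then lie in at most $24$ cells. Finally, $7\cdot24\le200$. ∎

Fix these owners, and let $t\ge1$. A 2-vertex is *$t$-heavy* if its thread has at least $t$ internal vertices. All other vertices are *$t$-light*. A vertex on $f$ is *$t$-active on $f$* if it is $t$-heavy or is owned by $f$. Otherwise it is *$t$-passive on $f$*. Thus a heavy vertex is active on two faces, and a light vertex is active on one. Lemma 7 gives:

> **(P)** Within distance $2L$ of any vertex on $f$, at most $200t$ vertices are $t$-passive on $f$. At most $200$ of them are branch vertices.

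Define a graph $H_t$ on $V(G)$ by joining two distinct vertices if they are close on a face on which both are $t$-active. Write $N_t(v)$ for the neighborhood of $v$ in $H_t$. Then $H_t\subseteq H_1$. Put
$$n=2L+10\rho+1\le(1+2.5\cdot10^{-9})D.$$
Every vertex has degree at most $2n$ in $H_1$. Every $t$-light vertex has degree at most $n$ in $H_t$. A clique of $H_1$ containing a branch vertex has size at most $2L+1$, so Lemma 5 gives
$$\omega(H_1)\le n-1.\tag{6}$$

## 5. A fractional coloring with room to spare

Given demands $w(v)\ge0$, a *fractional $w$-coloring* assigns nonnegative weights to independent sets so that the sets containing each vertex $v$ have total weight at least $w(v)$. Its *cost* is the sum of all the weights. For $w\equiv1$, the minimum cost is the fractional chromatic number $\chi_f$. For a function on vertices, we write $w(X)=\sum_{v\in X}w(v)$.

The next lemma is a weighted form of the bound of Molloy and Reed [18], whose local version is due to McDiarmid (see [9]). We include their argument for completeness.

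**Lemma 8.** *If $\omega(H)\le n-1$, then $H$ has a fractional $w$-coloring of cost at most*
$$\tfrac12\max_v\big(nw(v)+w(N(v))\big).$$

*Proof.* Let $S$ be a uniformly random maximum independent set of an induced subgraph $H'$. We claim that every $v\in V(H')$ satisfies
$$n\Pr(v\in S)+\mathbb E|S\cap N(v)|\ge2.\tag{7}$$
Condition on $S\setminus N[v]$. Let $Y$ be the set of vertices of $H'$ in $N[v]$ with no neighbor in this set. Then $v\in Y$, and $S\cap N[v]$ is a uniformly random maximum independent set of $H[Y]$. If $Y$ is a clique, the conditional value of the left side of (7) is $1+(n-1)/|Y|\ge2$. Otherwise $S$ contains at least two neighbors of $v$. This proves (7).

Now let $H'$ be induced by the vertices whose demands are not yet met. Add weight equally to all maximum independent sets of $H'$ until another demand is met, update $H'$, and repeat. Each vertex receives exactly its demand. Let $T$ be the total cost, and let $v$ be a vertex present in the last stage. Summing (7) over the stages, weighted by their costs, gives $2T\le nw(v)+w(N(v))$. ∎

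For $w\equiv1$, this gives $\chi_f(H_1)\le3n/2$. To do better, we first cover a small part of each demand by a random greedy independent set.

**Proposition 9.** $\chi_f(H_1)\le k_0$, *where* $k_0=(3/2-2\cdot10^{-8})D$.

*Proof.* Put $t=10^{-6}n$. Give the vertices independent arrival times, uniform in $[0,n]$. Process in order those that arrive by time $3$, accepting a vertex if none of its $H_t$-neighbors has been accepted. Let $S'$ be the accepted set, and put $x'(v)=n\Pr(v\in S')$.

Let $\varphi_v(s)$ be the probability that, in the process run without $v$, no vertex of $N_t(v)$ is accepted by time $s$. This function is nonincreasing, and
$$x'(v)=\int_0^3\varphi_v(s)\,ds,\qquad \varphi_v(s)\ge(1-s/n)^{|N_t(v)|}.$$
Hence every vertex satisfies
$$x'(v)\ge\tfrac12(1-e^{-6})-o(1)>0.498,$$
where $o(1)$ tends to zero uniformly as $D\to\infty$.

With probability $(1-3/n)(1-\varphi_v(3))$, the vertex $v$ does not arrive by time $3$ and a vertex of $N_t(v)$ is accepted. Also $\int_2^3\varphi_v(s)\,ds\ge\varphi_v(3)$. If $v$ is $t$-light, then $|N_t(v)|\le n$, and so
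$$x'(v)+\frac{x'(N_t(v))}{n}\ge1-\frac3n+\int_0^2\varphi_v(s)\,ds\ge2-e^{-2}-o(1)>1.86.$$

Obtain $S$ from $S'$ by deleting every $u$ that is close to another vertex $u'\in S'$ on a face where $u$ is $1$-active and $u'$ is $t$-passive. Then $S$ is independent in $H_1$. By (P), each $u$ has at most $400t$ candidates for $u'$. For each candidate, the probability that both vertices arrive by time $3$ is $9/n^2$. Therefore
$$x(u):=n\Pr(u\in S)\ge x'(u)-3600t/n\ge x'(u)-0.004.$$
Consequently,
$$0.49\le x(v)\le3\ \text{ for all }v,\qquad nx(v)+x(N_t(v))\ge1.85n\ \text{ for $t$-light }v.\tag{8}$$

Put $\theta=10^{-6}/4$. Use the distribution of $S$ with total weight $\theta n$. The remaining demands are $w(v)=1-\theta x(v)\in[0,1]$. We bound
$$\Phi(v):=nw(v)+w(N_1(v))=n+|N_1(v)|-\theta\big(nx(v)+x(N_1(v))\big)$$
in three cases.

* Suppose $v$ is $t$-heavy. By Lemma 4(a), its whole thread is close to it on both faces. Hence $|N_1(v)|\le2n-t$, and $\Phi(v)\le(3-4\theta)n$.
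* Suppose $v$ is $t$-light and $|N_1(v)\setminus N_t(v)|\le0.9n$. Then $\Phi(v)\le2.9n$.
* Suppose $v$ is $t$-light and $|N_1(v)\setminus N_t(v)|>0.9n$. By (8), $\Phi(v)\le3n-\theta n(1.85+0.9\cdot0.49)$.

In every case $\Phi(v)\le(3-2.2\theta)n$. By (6) and Lemma 8,
$$\chi_f(H_1)\le\theta n+\tfrac12(3-2.2\theta)n=(3/2-2.5\cdot10^{-8})n\le k_0.\qquad∎$$

## 6. From the fractional coloring to palettes

Planar graphs of bounded degree can be broken into pieces of bounded size while each vertex is rarely deleted. This is fractional fragility in the sense of Dvořák [6]; see also [7]. We need a bounded number of deletion sets, so we give the short derivation by Baker's layering technique [2]. It uses two published results.

* A planar graph of radius at most $q$ has tree-width at most $3q+1$ [20].
* A graph of tree-width at most $w$ and maximum degree at most $\Delta$, where $\Delta\geq1$, has a *tree-partition* with parts of size at most $24(w+1)\Delta$ [5, 22]. This is a partition of its vertices, indexed by the nodes of a tree, such that the ends of each edge lie in equal or adjacent parts.

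**Lemma 10.** *For all integers $\Delta,q\ge2$ there is an $M$ with the following property. Every planar graph $J$ of maximum degree at most $\Delta$ has a list of $q^2$ vertex sets such that each vertex belongs to at most $2q$ of them, and deleting any one of them leaves components of order at most $M$.*

*Proof.* We may assume that $J$ is connected. Fix a root. For each residue $i$ modulo $q$, let $X_i$ consist of the vertices whose distance from the root is congruent to $i$. Each component of $J-X_i$ lies in fewer than $q$ consecutive distance layers. Contracting the earlier layers and deleting the later ones shows that it is a subgraph of a planar graph of radius at most $q$.

Thus $J-X_i$ has a tree-partition with parts of size at most $W=24(3q+2)\Delta$. Root its tree. Let $X_{ij}$ be the union of $X_i$ and all parts whose depth is congruent to $j$ modulo $q$. Each vertex lies in at most $2q$ of the sets $X_{ij}$.

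The parts meeting a component of $J-X_{ij}$ form a subtree of height less than $q$. Each node of this subtree has at most $W\Delta$ children in it. So we can take $M=W(W\Delta+1)^q$. ∎

From now on, put
$$\delta=10^{-9},\qquad\tau=\lfloor10^{-33}D\rfloor.$$
The words *heavy*, *light*, *active* and *passive* refer to the threshold $\tau$. Partition $V(G)$ into *blocks* of two kinds.

* Split the interior of each thread with at least $\tau$ internal vertices into paths with between $\tau$ and $2\tau$ vertices. Their vertex sets are the *heavy blocks*.
* Split each face $f$ into paths with $r$ vertices, except possibly one with fewer. In each path, the light vertices owned by $f$ form a *light block*, if there are any.

All vertices of a block are active on the same faces, and we say that the block is active there. On each such face, their pairwise distances are less than $r$.

Let $\mathcal B$ be the graph whose vertices are the blocks. Two distinct blocks are adjacent if both are active on some face $f$ and a vertex of one conflicts through $f$ with a vertex of the other. Since $L=\ell+1+2r$, all vertices of the two blocks are then pairwise close on $f$.

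**Proposition 11.** *Using fewer than $k$ colors in total, we can give each block $B$ a palette $\Pi(B)$ so that adjacent blocks have disjoint palettes and*

$$(1+2\delta)|B|+402\le|\Pi(B)|\le2|B|\quad\text{if $B$ is heavy},\tag{9}$$

$$|\Pi(B)|\ge|B|+10^{-21}D\quad\text{if $B$ is light}.\tag{10}$$

*Proof.* An independent set of $H_1$ meets each block at most once, and the blocks it meets are independent in $\mathcal B$. By Proposition 9, $\mathcal B$ has a fractional coloring with demands $|B|$ and cost at most $k_0$.

*Breaking up $\mathcal B$.* Define a graph $J$ on the sectors. Join two sectors if they are consecutive on a face or contain a common heavy vertex. This graph is planar. To draw it, place the sector nodes inside their faces in cyclic order, and route each edge of the second kind through a common heavy vertex, which lies on just two faces.

Since $\tau$ and $r$ are linear in $D$, each sector meets $O(1)$ blocks active on its face. Each heavy block meets $O(1)$ sectors. Hence $J$ has maximum degree $O(1)$.

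For each block $B$, choose a vertex $v_B\in B$ and a face on which $B$ is active. Let $\sigma(B)$ be the sector of that face containing $v_B$. Each sector is the image of $O(1)$ blocks.

Suppose $B$ and $B'$ are adjacent because of a face $f$. The sectors of $f$ containing $v_B$ and $v_{B'}$ are at distance at most six in $J$. They are equal or adjacent to $\sigma(B)$ and $\sigma(B')$, respectively. Thus $\sigma(B)$ and $\sigma(B')$ are at distance at most eight.

Apply Lemma 10 to $J$, obtaining sets $X_1,\dots,X_m$ with $m=q^2$. Let $Y_i$ consist of the blocks $B$ for which $\sigma(B)$ has distance more than eight from $X_i$. Balls of radius eight in $J$ have size $O(1)$. We can therefore choose $q=O(1)$ so that every block lies in at least $(1-\delta)m$ of the sets $Y_i$. The map $\sigma$ sends each component of $\mathcal B[Y_i]$ into a single component of $J-X_i$. So each component of $\mathcal B[Y_i]$ has $O(1)$ blocks.

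*Rounding.* Put $\lambda=(1+5\delta)/m$. For each $i$, take a new set of $\lfloor\lambda k_0\rfloor$ colors, and treat each component of $\mathcal B[Y_i]$ separately.

Restrict the fractional coloring to the component, obtaining weights $y_I$ on its $O(1)$ independent sets $I$. Allocate $\lfloor\lambda y_I\rfloor$ of the new colors to each $I$, using disjoint sets of colors for different $I$. Add these colors to the palette of every block in $I$. Each block $B$ of the component receives at least $\lambda|B|-O(1)$ colors.

Over all $i$, we use at most $(1+5\delta)k_0$ colors. Adjacent blocks have disjoint palettes, and each block $B$ receives at least
$$(1-\delta)(1+5\delta)|B|-O(1)\ge(1+3\delta)|B|-O(1)$$
colors. Heavy blocks have at least $\tau$ vertices, so they satisfy (9) after we discard surplus colors.

*Extra colors for light blocks.* A light block has at most $(2L+1)/r+3<2\cdot10^{10}$ light neighbors in $\mathcal B$. Partition the light blocks greedily into at most $2\cdot10^{10}$ independent sets. For each of these sets, take $\lfloor10^{-20}D\rfloor$ new colors and add them to all its palettes. Now (10) holds.

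The total number of colors is at most
$$(1+5\delta)k_0+2\cdot10^{-10}D\le(3/2-10^{-8})D<k.\qquad∎$$

## 7. Choosing colors from the palettes

We color each vertex from the palette of its block, using distinct colors within each block. This handles every conflict through a face on which both vertices are active. It remains to handle conflicts through a face on which at least one of the two vertices is passive.

**Ordering the light vertices.** Two light vertices form a *bad pair* if they conflict through a face on which at least one of them is passive.

Let $X$ be a nonempty set of light vertices. Apply Lemma 6 to the incidence graph of $X$ and the faces. Faces containing exactly two vertices of $X$ account for at most $3|X|$ bad pairs in $X$. Faces containing at least three have at most $6|X|$ incidences with $X$. For each such incidence $(v,g)$, property (P) shows that $v$ conflicts through $g$ with at most $200\tau$ vertices passive on $g$.

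Thus $X$ contains at most $(1200\tau+3)|X|$ bad pairs. Since this holds for every $X$, we can order the light vertices so that each forms a bad pair with at most $2400\tau+6$ earlier vertices.

**Protecting the heavy palettes.** Let $B$ be a heavy block and $g$ one of its two faces. Let $F(B,g)$ be the set of vertices that are passive on $g$ and conflict through $g$ with some vertex of $B$. By (P), it contains at most $200$ branch vertices. At any moment of the coloring, call $(B,g)$ *full* if at least $\delta|B|$ vertices of $F(B,g)$ have received colors from $\Pi(B)$.

**Coloring the light vertices.** Take the light vertices in the order above. Color each vertex $v$ from its palette, avoiding the following colors.

1. Colors already used in its block.
2. Colors of earlier vertices that form a bad pair with $v$.
3. If $v$ is a 2-vertex, with $g$ the unique face on which it is passive: all colors of $\Pi(B)$, for every heavy block $B$ on $g$ such that $v\in F(B,g)$ and $(B,g)$ is full.

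To bound the third set, let $\mathcal F$ be the family of blocks appearing in rule 3. Count the pairs $(u,B)$ such that $B\in\mathcal F$, $u\in F(B,g)$, and $u$ has a color from $\Pi(B)$. By fullness, there are at least $\delta\sum_{B\in\mathcal F}|B|$ such pairs.

Each such $u$ is within distance $2(\ell+1)+r\le2L$ of $v$ on $g$. By (P), there are at most $200\tau$ choices of $u$.

Each $u$ belongs to at most two pairs. Indeed, among any three vertices that conflict with $u$ through $g$, two conflict with each other through $g$. This is clear if $|g|\le D$, and otherwise two of them lie on the same path of length $\ell$ starting at $u$. So among three blocks paired with $u$, two would be adjacent, and their palettes could not both contain the color of $u$.

By (9), rule 3 therefore excludes at most
$$\sum_{B\in\mathcal F}|\Pi(B)|\le2\sum_{B\in\mathcal F}|B|\le800\tau/\delta$$
colors. Rules 2 and 3 together exclude at most
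$$2400\tau+6+800\tau/\delta<10^{-21}D$$
colors. By (10), a color is always available for $v$.

**Coloring the heavy vertices.** Let $B$ be a heavy block with faces $f,g$. Once $(B,g)$ is full, rule 3 ensures that any further vertex of $F(B,g)$ receiving a color from $\Pi(B)$ is a branch vertex. Hence at most $\delta|B|+1+200$ colors of $\Pi(B)$ appear on $F(B,g)$. The same holds for $f$.

By (9), at least $|B|$ colors of $\Pi(B)$ appear on neither $F(B,f)$ nor $F(B,g)$. Color $B$ injectively with these colors, and do this for every heavy block.

**Validity.** Suppose $u$ and $v$ conflict through a face $g$. If both are active on $g$, they lie in the same block or in adjacent blocks, so their colors differ. Otherwise we may assume that $u$ is passive on $g$, and hence light. If $v$ is light, they form a bad pair, and rule 2 applies. If $v$ lies in a heavy block $B$, then $u\in F(B,g)$, so the color of $u$ was avoided on $B$.

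We have obtained a valid coloring of $G$ with fewer than $k$ colors. This contradicts the choice of $G$ and proves Theorem 2, and with it Theorem 1. ∎
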